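\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\CS}{{\mathbb S}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\bK}{\breve K}
\newcommand{\new}{{\rm new}}
\newcommand{\der}{{\rm der}}
\newcommand{\ab}{{\rm ab}}
\newcommand{\disc}{{\rm disc}}
\newcommand{\IC}{{\rm IC}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Adm}{\operatorname{Adm}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\val}{\operatorname{val}}
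\newcommand{\EP}{\operatorname{EP}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A geometric Jacquet-Langlands correspondence for the whole weight filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $X$ be a Shimura variety of Hodge type, with Iwahori level at a prime $p$ where its group $G$ is unramified. Under mild hypotheses, we identify every graded piece of the weight filtration on the $p$-new middle cohomology of $X$. Each piece is canonically the space of $p$-new algebraic modular forms on a definite inner form $G'$, tensored with a vector space whose dimension is a Betti number of the compact dual. Helm had obtained the two extreme pieces for certain $U(2)$ Shimura varieties.

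The isomorphism is built from the strata of dimension zero and one in the special fiber. It requires neither a semistable model nor a compactification.

We also show that Helm's theorem has no unrestricted integral form. For his varieties, in every even dimension and for every $l\neq p$, there are levels at which the weight spectral sequence with $\ZZ_l$ coefficients does not degenerate at $E_2$.

\section{Introduction}

Suppose that $G$ is the group of a Shimura variety, and that $G'$ is an inner form of $G$ which is compact modulo its center at infinity. A comparison of trace formulas can show that the same Hecke eigenvalues occur for the two groups, and can compare their multiplicities; see \cite{KS} for representations with a Steinberg component. It gives no map between the spaces in which the eigenvalues occur. For modular curves such a map comes from bad reduction. The two extreme graded pieces of the weight filtration on $H^1(X_0(p))$ are spaces of functions on the supersingular points, a fact that underlies Ribet's work on level lowering \cite{Ri}.

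Helm \cite{He} carried this idea into higher dimension. He considers a proper Shimura variety $X$ attached to a unitary group of signature $(1,1)$ at every real place of a totally real field $F^+$. The degree $d$ of $F^+$ is even, and $X$ has Iwahori level at a prime $p$ inert in $F^+$. From a semistable resolution he deduces that the pieces of $H^d(X,\QQ_l)$ of weights $0$ and $2d$ are spaces of $p$-new algebraic modular forms on $G'$ (\cite{He}, Theorem 7.3). His theorem leaves the intermediate weights undetermined.

The geometry behind this result has since been developed much further. Tian and Xiao \cite{TX1}, \cite{TX2} describe the corresponding strata for quaternionic Shimura varieties and obtain Jacquet-Langlands maps from cycle classes at primes of good reduction. Xiao and Zhu \cite{XZ} construct such maps for more general groups, again at hyperspecial level. At a prime of bad reduction, van Hoften \cite{vH1} finds algebraic modular forms in the vanishing cycles of paramodular Siegel threefolds. Most recently, van Hoften and Sempliner \cite{vHS} compare the cohomology of different Shimura varieties by means of Igusa stacks. Their isomorphism and direct summand statements (Theorem 1, parts (3) and (4)) impose conditions on the parameter at $p$ that exclude the Steinberg representation, which is the one at issue in Helm's theorem.

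Here we treat all of the weights, and we do so for general groups. Let $X$ be a Shimura variety of Hodge type and dimension $d$, not necessarily proper, such that $G^{\der}$ is simply connected and $G^{\rm ad}$ is $\QQ$-simple. Suppose that $X$ has Iwahori level at an odd prime $p$ at which $G$ is unramified. Our main result, Theorem~\ref{thm:main}, gives for every $k$ a canonical isomorphism
$$S_{\new}\otimes M_k\ \stackrel{\sim}{\longrightarrow}\ \gr^W_k H^d_!(X,\QQ_l)_{\new}.$$
Here $H_!$ is interior cohomology, $S_{\new}$ is the space of $p$-new algebraic modular forms on $G'$, and $M_k$ is a vector space attached to the local model, whose dimension is the $k$th Betti number of the compact dual. The isomorphisms respect the prime-to-$p$ Hecke operators, Frobenius, and monodromy. For Helm's groups (where we also allow $p=2$) the cases $k=0$ and $k=2d$ give his theorem, and the conditions that $d$ be even and $p$ be inert disappear. The theorem applies equally to Hilbert and Siegel varieties, to unitary groups of any rank and signature, and to spin groups. We consider only constant coefficients.

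Section~\ref{sec:basic} recalls what we need about integral models. In section~\ref{sec:strata} we describe the Kottwitz-Rapoport strata of dimension at most one, using methods of G\"ortz and Yu \cite{GY}, G\"ortz and He \cite{GHe}, and Chai \cite{Ch}. Section~\ref{sec:nearby} concerns the constituents of the nearby cycles that are supported on points. Their multiplicities were found by G\"ortz and Haines \cite{GH}, and the idea of discarding all other constituents appears in the work of Arkhipov and Bezrukavnikov \cite{AB}. In section~\ref{sec:cohomology} we show that the new part of the contribution of these constituents survives in the cohomology of $X$, and that it is new there as well. This much is geometric. To see that nothing else is new we count dimensions, using a vanishing theorem of Boxer and Pilloni \cite{BP} and a comparison of volumes in the manner of Kottwitz \cite{Ko2}, which is carried out in the appendix.

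One would naturally like a version with $\ZZ_l$ coefficients, a question raised in \cite{He}, Remark 7.4. Section~\ref{sec:integral} shows that it fails, for every $l\neq p$, already for the highest weight quotient of Helm's own varieties. The failure includes surfaces, so the assertion made in \cite{He} for $d=2$ requires a restriction on $l$ or on the level.

Throughout, cohomology is taken after base change to an algebraic closure, direct images are derived, and Frobenius means geometric Frobenius. We omit Tate twists from Gysin maps and from Poincar\'e duality.

\section{Definitions and known properties}\label{sec:basic}

Fix a Shimura datum $(G,\CD)$ of Hodge type, of dimension $d\geq 1$. We assume that $G^{\der}$ is simply connected and that $G^{\rm ad}$ is $\QQ$-simple, and we write $\nu:G\to G^{\ab}$ for the quotient by $G^{\der}$. Let $b_k$ be the $k$th Betti number of the compact dual $\check{\CD}$, and let $e=\sum_k b_k$ be its Euler characteristic.

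Fix a prime $p$ such that $G_{\QQ_p}$ is unramified, an embedding $\overline\QQ\to\overline\QQ_p$, and a prime $l\neq p$. We take $p$ odd, except that $p=2$ is allowed for the unitary groups of \cite{He}, section 2. Fix also a sufficiently small compact open subgroup $U^p$ of $G(\A_f^p)$.

Let $L$ be the completed maximal unramified extension of $\QQ_p$, and let $\sigma$ be its automorphism lifting $x\mapsto x^p$. Choose a $\sigma$-stable Iwahori subgroup $\bK$ of $G(L)$. The Iwahori-Weyl group then has a length function $\ell$ and a Bruhat order. Let $[\mu]$ be the Weyl orbit of minuscule cocharacters given by the Shimura datum. The translations $t_\lambda$ with $\lambda\in[\mu]$ have length $d$, and $\Adm(\mu)$ denotes the set of elements lying below one of them. It has a unique element $\tau$ of length zero. We lift $\tau$ to $G(L)$ and put $\sigma'(g)=\tau\sigma(g)\tau^{-1}$.

Let $G_1$ be the product of those $\QQ_p$-simple factors of $G^{\der}_{\QQ_p}$ on which $\mu$ is not central, and let $\CS$ be the set of simple affine reflections of $G_1$ over $L$. Both $\sigma$ and $\sigma'$ permute $\CS$. Call $J\subset\CS$ {\em spherical} if it generates a finite group. Such a $J$ defines a parahoric subgroup $\bK_J\supset\bK$ of $G(L)$. If $J$ is $\sigma$-stable, we let $K_J$ be the group of $\sigma$-fixed points of $\bK_J$, and we let $X_J$ be the Shimura variety of level $U^pK_J$. If $J$ is $\sigma'$-stable, we let $K'_J$ be the group of $\sigma'$-fixed points. The subscript is dropped when $J$ is empty.

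Let $q$ be a power of $p$ such that $G$ splits over the fraction field of $\ZZ_q=W(\FF_q)$. We will use the following three facts.
\begin{enumerate}
\item[(A)] The variety $X_J$ has a flat model $\CX_J$ over $\ZZ_q$, to which the abelian scheme given by a symplectic embedding extends. As $U^p$ varies these models form a finite \'etale tower with an action of $G(\A_f^p)$. The map $X\to X_J$ extends to a proper equivariant map $\pi_J:\CX\to\CX_J$. There is a smooth $G(\A_f^p)$-invariant map from $\CX_J$ to the quotient stack of a projective local model $\CM_J$ by a parahoric group scheme. The generic fiber of $\CM_J$ is $\check\CD$. Its special fiber is the union of the orbits, in the affine flag variety of type $J$, of the elements of $\Adm(\mu)$.
\end{enumerate}
We write $Y_J$ for the geometric special fiber of $\CX_J$. The preimages in $Y_J$ of the orbits are the {\em strata}. Each has the dimension of its orbit, so the stratum $Y_w$ of $Y$ has dimension $\ell(w)$.
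\begin{enumerate}
\item[(B)] The isocrystal at a point of the stratum of $Y_J$ indexed by $w$ is represented by an element of $\bK_Jw\bK_J$. The point is called basic if this element is $\sigma$-conjugate to $\tau$. There is an inner form $G'$ of $G$, compact modulo center at infinity, with $G'(\A_f^p)=G(\A_f^p)$ and $G'(\QQ_p)=G(L)^{\sigma'}$, such that the perfection of the basic locus of $Y_J$ is
$$G'(\QQ)\backslash \bigl(D_J\times G(\A_f^p)/U^p\bigr),$$
where
$$D_J=\{g\in G(L)/\bK_J:\ g^{-1}\tau\sigma(g)\in\bK_J\Adm(\mu)\bK_J\}.$$
This description is compatible with $\pi_J$ and with $G(\A_f^p)$, and the stratum of a point is given by the double coset of $g^{-1}\tau\sigma(g)$.

\item[(C)] Inertia acts unipotently on the nearby cycles $R\Psi\QQ_l$ of $\CM$. For every $q$ as above, the trace of Frobenius on them is the element
$$z=q^{d/2}\sum_{\lambda\in[\mu]}\Theta_\lambda=\sum_{w\in\Adm(\mu)}(-1)^{d-\ell(w)}R_w(q)\,T_w$$
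of the Iwahori-Hecke algebra. Here $\Theta$ is Bernstein's homomorphism, given by $\Theta_\lambda=q^{-\langle\rho,\lambda\rangle}T_{t_\lambda}$ for dominant $\lambda$, and $\rho$ is half the sum of the positive roots. Each $R_w$ is a Kazhdan-Lusztig $R$-polynomial, monic of degree $d-\ell(w)$.
\end{enumerate}
For (A) and (B) see \cite{KP}, \cite{KPZ}, and \cite{vH2}, Theorems 2 and 3 and section 3; for the unitary groups of \cite{He} see \cite{RZ}. For (C) see \cite{HN} and \cite{PZ}, and for the second formula \cite{HP}, Corollary 3.6. Depending on conventions, the labels of the strata in (A) and (C) may differ from those in (B) by inversion and by $\sigma$. This does not affect any of the arguments.

For $\sigma'$-stable spherical $J$, let $X'_J$ be the finite set $G'(\QQ)\backslash G'(\A_f)/U^pK'_J$. The group $G'$ also has abelianization $G^{\ab}$, so there is a map
$$\nu:X'\to\nu(G'(\QQ))\backslash G^{\ab}(\A_f)/\nu(U^pK').$$
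Let $S$ be the space of $\QQ_l$-valued functions on $X'$, that is, of algebraic modular forms of trivial weight. Let $H^i_!(X)$ be the image of $H^i_c(X,\QQ_l)$ in $H^i(X,\QQ_l)$.

\begin{definition}
The space $H^i_{\new}$ is the intersection of the kernels of the trace maps $H^i_!(X)\to H^i_!(X_J)$, for $J$ nonempty. The space $S_{\new}$ consists of the functions in $S$ whose sum is zero on each fiber of $X'\to X'_J$, for $J$ nonempty, and on each fiber of $\nu$.
\end{definition}

The condition on $\nu$ removes the one-dimensional automorphic representations. It follows from the other conditions whenever $\CS$ contains a spherical $\sigma'$-orbit.

\section{Description of the small strata}\label{sec:strata}

We begin with the strata that are finite sets.

\begin{lemma}\label{lem:points}
Let $J$ be spherical and $\sigma$-stable. Then $Y_J$ has a stratum of dimension zero if and only if $J$ is $\sigma'$-stable. In that case the stratum is unique, and is equal to $X'_J$. In particular $Y_\tau=X'$.
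\end{lemma}
\begin{proof}
The orbit of $w$ is a point exactly when $w$ normalizes $\bK_J$. The Iwahori subgroups of $\bK_J$ are conjugate under $\bK_J$, so the coset $\bK_Jw$ then contains an element of length zero. For admissible $w$ this element is $\tau$, and $\tau$ normalizes $\bK_J$ exactly when $J$ is $\sigma'$-stable.

In that case Lang's theorem for $(\bK_J,\sigma')$ shows that all of $\bK_J\tau$ is $\sigma$-conjugate to $\tau$. It also shows that the cosets $g\bK_J$ with $g^{-1}\sigma'(g)\in\bK_J$ form the set $G'(\QQ_p)/K'_J$. Now apply (B).
\end{proof}

The admissible elements of length one have the form $s\tau$ with $s\in\CS$. For each such $s$, put $Z_s=Y_{s\tau}\cup X'$. This is the preimage of a Schubert curve $\PP^1$ in the local model, so it is a smooth curve, closed in $Y$.

\begin{lemma}\label{lem:exist}
Every $\sigma'$-orbit in $\CS$ contains an $s$ such that $s\tau$ is admissible.
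\end{lemma}
\begin{proof}
The orbit meets every connected component of the affine Dynkin diagram of some $\QQ_p$-simple factor of $G_1$. It therefore contains an $s$ lying in a component on which $\mu$ is not central. Suppose that $s\tau$ is not admissible. Then $s$ occurs in no reduced word for any $t_\lambda\tau^{-1}$ with $\lambda\in[\mu]$. The projections to this component of the elements $t_\lambda t_{\lambda'}^{-1}$ thus lie in a finite group, and being translations they are trivial. This makes $\mu$ central on the component, a contradiction.
\end{proof}

\begin{proposition}\label{prop:curves}
Let $s\tau$ be admissible, and let $O$ be the $\sigma'$-orbit of $s$.
\begin{enumerate}
\item If $O$ is spherical, the intersections of $X'$ with the connected components of $Z_s$ are the fibers of $X'\to X'_O$.
\item Otherwise, each connected component of $Z_s$ meets $X'$ in a union of fibers of $\nu$.
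\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $O$ is spherical. We argue as in \cite{GY} and \cite{GHe}. Since $\bK\cup\bK s\bK$ lies in $\bK_O$, Lang's theorem shows that $Z_s$ is basic, and that its preimage in $D_\emptyset$ is $G'(\QQ_p)\times^{K'_O}C_s$. Here $C_s$ is the closed Deligne-Lusztig curve attached to $s$ in the flag variety $\bK_O/\bK$, with Frobenius $\sigma'$. It contains all of the rational points $K'_O/K'$. It is connected, because $s$ lies in no proper $\sigma'$-stable subset of $O$ (see \cite{BR}). This proves (1).

Now suppose that $O$ is not spherical, so that $O$ is a union of connected components of the diagram. We first check that $Y_{s\tau}$ has no basic point. Such a point would give a $g$ with $g^{-1}\sigma'(g)\in\bK s\bK$. In each component, the infinite word $s\,\sigma'(s)\,\sigma'^2(s)\cdots$ repeats a Coxeter element, so it is reduced \cite{Sp}. The alcoves $g\bK$ and $\sigma'^n(g)\bK$ would then be at distance $n$ for every $n$. This is impossible, since $\sigma'$ is an automorphism of the building that fixes the base alcove.

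The rest of the argument follows Chai \cite{Ch}. Let $C$ be a component of $Z_s$, and let $y\in C\cap X'$. Choose a prime $v\neq p$ at which $G$ is split, with $U^p=U^{pv}U_v$. Let $\tilde Z$ be the limit of the curves $Z_s$ as the level at $v$ shrinks, and let $\tilde y\in\tilde Z$ lie over $y$. Let $\Delta\subset U_v$ be the geometric monodromy group of $\tilde Z$ over $C$, based at $\tilde y$.

The group $\Delta$ is infinite. Otherwise the $v$-adic Tate module of the abelian scheme would be geometrically constant on a finite cover of $C$. Its Frobenius eigenvalues would then show that the Newton polygon is constant on $C$. But at a point other than those of $X'$, the Newton cocharacter is the sum of the central one at $y$ and a nonzero rational cocharacter of $G^{\der}$. These two are orthogonal for the trace form of the symplectic representation, so the sum of the squares of the slopes is larger there than at $y$. On the other hand $\nu(\Delta)$ is finite, by \cite{De}, 1.3.1. Hence $\Delta\cap G^{\der}(\QQ_v)$ is an infinite compact group.

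Let $\Sigma\subset G^{\der}(\QQ_v)$ be the stabilizer of the connected component of $\tilde Z$ through $\tilde y$. It is a closed subgroup, and we have just seen that its Lie algebra is nonzero. It contains the stabilizer $\Gamma$ of $\tilde y$, which is conjugate to a $v$-arithmetic subgroup of $G'^{\der}(\QQ)$ and so is cocompact and Zariski dense. The Lie algebra of $\Sigma$ is therefore a nonzero ideal, and $\Sigma$ meets some simple factor $B$ of $G^{\der}(\QQ_v)$ in an open subgroup. The normalizer of $\Sigma\cap B$ in $B$ is open. It is also unbounded, as it contains the projection of $\Gamma$. By a theorem of Tits \cite{Pr} it is all of $B$. Thus $\Sigma\cap B$ is open and normal in $B$, and so $B\subset\Sigma$.

It follows that the image of $\tilde yB$ in $X'$ lies on $C$. By strong approximation for $G'^{\der}$, this image is the fiber of $\nu$ through $y$.
\end{proof}

Let $R\subset S$ be the span of the characteristic functions of the sets $C\cap X'$, where $C$ runs over the components of all the curves $Z_s$. Let $S^\circ$ be the orthogonal complement of $R$ for the standard pairing on $S$. Both spaces are defined over $\QQ$, where the pairing is positive definite. Combining this with Lemma~\ref{lem:exist} and Proposition~\ref{prop:curves}, we obtain:

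\begin{corollary}\label{cor:circ}
We have $R\cap S^\circ=0$ and $S_{\new}\subset S^\circ$. An element of $S^\circ$ has sum zero on each fiber of $X'\to X'_J$, for every nonempty $\sigma'$-stable spherical $J$.
\end{corollary}

\section{Nearby cycles}\label{sec:nearby}

Let $\Psi_J$ denote the perverse sheaf $R\Psi\QQ_l[d]$, either on the local model or on $Y_J$. By (A), the second is the pullback of the first. This pullback is exact on equivariant perverse sheaves and respects weights and intermediate extensions. We may therefore work on the local model throughout this section.

Let $\IC_w$ be the intermediate extension of $\QQ_l[\ell(w)]$ from the stratum indexed by $w$; it has weight $\ell(w)$. Put $\delta=\IC_\tau$. The following computation of multiplicities is essentially due to G\"ortz and Haines \cite{GH}.

\begin{proposition}\label{prop:mult}
The sheaf $\Psi$ is mixed. Over $\overline\FF_p$, the graded pieces of its weight filtration have canonical decompositions
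$$\gr_k\Psi=\bigoplus_{w\in\Adm(\mu)}\IC_w\otimes M_k(w).$$
The space $M_k(w)$ vanishes unless $\ell(w)\leq k\leq 2d-\ell(w)$, and it has dimension one for $k=2d-\ell(w)$. The space $M_k=M_k(\tau)$ has dimension $b_k$, and Frobenius acts on it with the single eigenvalue $q^{k/2}$.
\end{proposition}
\begin{proof}
By equivariance, the geometric constituents of $\Psi$ are among the $\IC_w$. Let $m_w$ be the trace of Frobenius on the multiplicity space of $\IC_w$ in the semisimplification of $\Psi$. The trace function of $\IC_w$ is $(-1)^{\ell(w)}B_w$, where $B_w=\sum_{x\leq w}P_{x,w}(q)T_x$ and the $P_{x,w}$ are the Kazhdan-Lusztig polynomials. Hence
$$z=\sum_w(-1)^{d-\ell(w)}m_wB_w,\qquad R_x=\sum_{w\geq x}(-1)^{\ell(w)-\ell(x)}m_wP_{x,w}.$$
For $x<w$ we have $\deg P_{x,w}<\ell(w)-\ell(x)$. Descending induction therefore shows that $m_w$ is a monic polynomial in $q$ of degree $d-\ell(w)$. The same polynomial serves for all powers of $q$. So the Frobenius eigenvalues on the multiplicity space are the $q^j$, with multiplicities given by the coefficients of $m_w$. Since $\IC_w(-j)$ has weight $\ell(w)+2j$, and pure perverse sheaves are geometrically semisimple (\cite{BBD}, 5.3.8), only the dimension of $M_k$ remains to be found.

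Apply to $z$ the character $T_w\mapsto(-1)^{\ell(w)}$. It kills $B_w$ when $\ell(w)>0$, because $P_{x,w}=P_{sx,w}$ whenever $sw<w$. It sends $\Theta_\lambda$ to $(-1)^dq^{-\langle\rho,\lambda\rangle}$ for $\lambda\in[\mu]$. Thus
$$m_\tau=\sum_{\lambda\in[\mu]}q^{d/2-\langle\rho,\lambda\rangle}.$$
The exponents are the dimensions of the Schubert cells of $\check\CD$.
\end{proof}

On the local models $\Psi_J$ is the direct image of $\Psi$, so it too is mixed. We next determine which constituents can be attached to $\delta$.

\begin{lemma}\label{lem:ext}
Over $\overline\FF_p$, the groups $\Ext^1(\IC_w,\delta)$ and $\Ext^1(\delta,\IC_w)$ vanish unless $\ell(w)=1$. If $\ell(w)=1$, they are spanned by the restriction map and the Gysin map, respectively, of the point $\tau$ in the Schubert curve.
\end{lemma}
\begin{proof}
By duality it is enough to treat the first group, which is dual to the stalk of ${\mathcal H}^{-1}(\IC_w)$ at $\tau$. The cases $\ell(w)\leq1$ are clear. If $\ell(w)\geq 2$, choose $s$ with $sw<w$. Then $\IC_w$ is equivariant for the parahoric group attached to $s$, so its stalks at $\tau$ and $s\tau$ agree. The stratum of $s\tau$ has dimension one and is not open in the support. The stalk there is therefore concentrated in degrees less than $-1$.
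\end{proof}

\begin{lemma}\label{lem:nonsplit}
Over $\overline\FF_p$, no $\IC_{s\tau}$ is a quotient of $\Psi$.
\end{lemma}
\begin{proof}
The Schubert curve $C$ of $s\tau$ is a fiber of the projection to the affine flag variety of type $\{\tau^{-1}s\tau\}$. Over $\ZZ_q$ this projection extends to a proper map of local models, which is an isomorphism on generic fibers. The direct image of $\Psi$ is thus again a sheaf of nearby cycles, hence perverse, and so $H^1(C,\Psi)=0$. This group is dual to $\Hom(\Psi,\IC_{s\tau})$.
\end{proof}

\section{Cohomology}\label{sec:cohomology}

From now on $\Psi$, $\delta$ and $\IC_w$ are sheaves on $Y$. In particular $H^0(Y,\delta)=S$, and $\IC_{s\tau}$ is the shifted constant sheaf on $Z_s$. All the cohomology groups below have weight filtrations, and the functor $\gr_k$ is exact on them. We will repeatedly use Deligne's bounds (\cite{BBD}, 5.1.14): $H^i_c(Y,W_m\Psi)$ has weights at most $m+i$, and $H^i(Y,\Psi/W_m\Psi)$ has weights at least $m+1+i$. We will also use the canonical maps
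\begin{equation}\label{eq:special}
H^0_c(Y,\Psi)\to H^d_c(X,\QQ_l)\to H^d(X,\QQ_l)\to H^0(Y,\Psi)
\end{equation}
of \cite{SGA7}, XIII.2.1. They exist whether or not $\CX$ is proper, and their composite is the map that forgets supports.

Let $\CA_k\subset W_k\Psi$ be the preimage of the summand $\delta\otimes M_k$ of $\gr_k\Psi$, so that there is an exact sequence
\begin{equation}\label{eq:A}
0\to W_{k-1}\Psi\to\CA_k\to\delta\otimes M_k\to0.
\end{equation}
The groups $H^0_c(Y,W_{k-1}\Psi)$ and $H^1_c(Y,W_{k-2}\Psi)$ have weights less than $k$. The long exact sequence therefore gives
\begin{equation}\label{eq:ker}
\gr_kH^0_c(Y,\CA_k)=\ker\bigl(\partial:S\otimes M_k\to H^1_c(Y,\gr_{k-1}\Psi)\bigr).
\end{equation}
The extension that defines $\partial$ comes from the local model. By Lemma~\ref{lem:ext}, $\partial$ is a sum of Gysin maps $S\to H^2_c(Z_s,\QQ_l)$, each tensored with a linear map $M_k\to M_{k-1}(s\tau)$. A Gysin map sends a function to its sums over the components of $Z_s$. Hence $\partial$ vanishes on $S^\circ\otimes M_k$. Using $\CA_k\subset\Psi$ and (\ref{eq:special}), we obtain a map
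$$\alpha_k:S^\circ\otimes M_k\to\gr_kH^d_!(X)$$
that depends on no choices.

\begin{proposition}\label{prop:inj}
The map $\alpha_k$ is injective.
\end{proposition}
\begin{proof}
Suppose that $\alpha_k(x)=0$, and let $\tilde x$ be the image of $x$ in $\gr_kH^0(Y,W_k\Psi)$. By (\ref{eq:special}), $\tilde x$ vanishes in $\gr_kH^0(Y,\Psi)$. It is thus the boundary of a class of weight $k$ in $H^{-1}(Y,\Psi/W_k\Psi)$. This class comes from $H^{-1}(Y,\gr_{k+1}\Psi)$, since $H^{-1}(Y,\Psi/W_{k+1}\Psi)$ has weights at least $k+1$.

Projecting from $W_k\Psi$ to $\delta\otimes M_k$, we find that $x$ is in the image of the boundary map
$$H^{-1}(Y,\gr_{k+1}\Psi)\to S\otimes M_k.$$
By Lemma~\ref{lem:ext}, this map is a sum of restriction maps $H^0(Z_s,\QQ_l)\to S$ tensored with linear maps. So $x$ lies in $R\otimes M_k$, and $x=0$ by Corollary~\ref{cor:circ}.
\end{proof}

\begin{proposition}\label{prop:new}
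The image of $\alpha_k$ lies in $\gr_kH^d_{\new}$.
\end{proposition}
\begin{proof}
Fix a nonempty $\sigma$-stable spherical $J$, and write $\pi=\pi_J$. Since $\pi$ is proper, the trace on the generic fiber induces a map $\pi_*\Psi\to\Psi_J$ compatible with (\ref{eq:special}). Consider the composite
$$t:\pi_*\CA_k\to\Psi_J\to\Psi_J/W_{k-1}\Psi_J.$$
Its restriction to $\pi_*W_{k-1}\Psi$ is a Frobenius-invariant map from a complex of weights at most $k-1$ to one of weights at least $k$. Over $\overline\FF_p$ such a map vanishes (\cite{BBD}, 5.1.15). By (\ref{eq:A}), $t$ factors through a map of perverse sheaves
$$u:\pi_*\delta\otimes M_k\to\Psi_J/W_{k-1}\Psi_J.$$
It is enough to prove that $u$ kills every global section $x\in S^\circ\otimes M_k$. For then the trace of a lift of $x$ to $H^0_c(Y,\CA_k)$ comes from $H^0_c(Y_J,W_{k-1}\Psi_J)$, and so has weight less than $k$.

The source of $u$ has finite support. If $J$ is not $\sigma'$-stable, Lemma~\ref{lem:points} shows that no constituent of $\Psi_J$ has finite support, and hence $u=0$. Assume then that $J$ is $\sigma'$-stable. The largest subobject of $\Psi_J/W_{k-1}\Psi_J$ with finite support is pulled back from the local model. As the parahoric group is connected, this subobject is the constant sheaf on $X'_J$ attached to a vector space $V$, compatibly with the action of $G(\A_f^p)$ on the tower. The map $u$ takes values in it.

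Let $\CN\subset\pi_*\delta$ be the sheaf of functions on the fibers of $X'\to X'_J$ whose sum is zero on each fiber, and on each set $C\cap X'$ where $C$ is a component of some $Z_s$ contracted by $\pi$. By Corollary~\ref{cor:circ}, $x$ is a section of $\CN\otimes M_k$. We will show that $u$ vanishes on this sheaf.

The factorization $u$ need not be unique, but its restriction to $\CN\otimes M_k$ is. Indeed, ${}^pH^1(\pi_*W_{k-2}\Psi)$ has weights less than $k$. The image of ${}^pH^0(\pi_*\CA_k)$ in $\pi_*\delta\otimes M_k$ is therefore the kernel of
$$\pi_*\delta\otimes M_k\to{}^pH^1(\pi_*\gr_{k-1}\Psi).$$
This map is again built from the Gysin maps of the components $C$ of the curves $Z_s$. If $\pi$ is finite on $C$, then $C$ contributes nothing to ${}^pH^1$. If $\pi$ contracts $C$, its Gysin map is summation over $C\cap X'$. So $\CN\otimes M_k$ lies in the image of ${}^pH^0(\pi_*\CA_k)$, where $u$ is determined by ${}^pH^0(t)$.

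The restriction of $u$ to $\CN\otimes M_k$ is consequently compatible with changes of $U^p$ and with the action of $G(\A_f^p)$. Let $\tilde y=[g_p,g^p]$ be a point of the limit of the sets $X'_J$. The map on stalks $\CN_{\tilde y}\otimes M_k\to V$ is invariant under the stabilizer of $\tilde y$. This stabilizer contains $(g^p)^{-1}\gamma g^p$ for every $\gamma$ in $G'(\QQ)\cap g_pK'_Jg_p^{-1}$, and that element acts on the fiber $g_pK'_J/K'$ by $\gamma^{-1}$. By weak approximation for $G'^{\der}$, the resulting action on the fiber is transitive. Since $\CN_{\tilde y}$ is a stable space of functions with sum zero, it has no nonzero invariant quotient. The map on stalks is therefore zero.
\end{proof}

It remains to bound the size of $H^d_{\new}$.

\begin{lemma}\label{lem:vanish}
We have $H^i_{\new}=0$ for $i\neq d$.
\end{lemma}
\begin{proof}
The statement concerns Betti cohomology, so we may use $\overline\QQ_p$ coefficients. Choose a Borel subgroup and maximal torus $T$ of $G_{\QQ_p}$ adapted to $K$, and let $T^+\subset T(\QQ_p)$ be the monoid of dominant elements. Let ${}^MW$ be the set of minimal coset representatives, in the absolute Weyl group, for the Weyl group of the centralizer of $\mu$.

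For constant coefficients, a system of eigenvalues $\theta$ of the operators $[KtK]$, $t\in T^+$, has {\em small slope} if for all distinct $w,w'\in{}^MW$ there is a $t\in T^+$ with
$$\val_p\theta(t)<\val_p\bigl((\rho-w^{-1}w'\rho)(t)\bigr).$$
Boxer and Pilloni prove that such systems occur in interior cohomology only in degree $d$ (\cite{BP}, section 1.3 and Theorem 6.10.2).

The Iwahori-Hecke algebra of $G_1(\QQ_p)$ has one standard generator $T_O$ for each $\sigma$-orbit $O$ in $\CS$. The operator $1+T_O$ is the trace to $X_O$ followed by pullback, so $T_O=-1$ on $H^i_{\new}$. Take $t\in T^+\cap G_1(\QQ_p)$ strictly dominant for $G_1$. Then $[KtK]$ is a product of the $T_O$, so it acts on $H^i_{\new}$ by $\pm1$. On the other hand $\rho-w^{-1}w'\rho$ is a nonempty sum of positive roots of $G_1$, so its value at $t$ has positive valuation. Thus $H^i_{\new}$ has small slope.
\end{proof}

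\begin{theorem}\label{thm:main}
For every $k$, the map $\alpha_k$ is an isomorphism
$$S_{\new}\otimes M_k\ \stackrel{\sim}{\longrightarrow}\ \gr_kH^d_{\new},\qquad \dim M_k=b_k.$$
These isomorphisms commute with the prime-to-$p$ Hecke operators and with Frobenius. They carry the monodromy operator of $\bigoplus_kM_k$ to that of $\bigoplus_k\gr_kH^d_{\new}$.

If $\CX$ is proper, then $\gr_kH^d_{\new}$ is all of $\gr_kH^d(X,\QQ_l)$ for $k=0$ and $k=2d$.
\end{theorem}
\begin{proof}
By Corollary~\ref{cor:circ} and Propositions~\ref{prop:mult}, \ref{prop:inj} and \ref{prop:new}, we have
$$e\dim S_{\new}\leq e\dim S^\circ\leq\dim H^d_{\new}.$$
The two ends are equal, by Lemma~\ref{lem:vanish} and Proposition~\ref{prop:euler} of the appendix. Hence $S^\circ=S_{\new}$, and each $\alpha_k$ maps onto $\gr_kH^d_{\new}$.

The construction of $\alpha_k$ commutes with Frobenius. It also commutes with pullback along the finite \'etale maps of the tower, since these respect the maps to the local model. In the limit $\alpha_k$ is therefore $G(\A_f^p)$-equivariant. The monodromy operator $N$ of $\Psi$ lowers weights by two, and on graded pieces it preserves the summands with finite support. It thus maps $\CA_k$ to $\CA_{k-2}(-1)$, which gives $N\alpha_k=\alpha_{k-2}(1\otimes N)$.

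Finally suppose that $\CX$ is proper, so that the maps (\ref{eq:special}) are isomorphisms. By Proposition~\ref{prop:mult}, we have $\CA_{2d}=\Psi$, and $\gr_{2d-1}\Psi$ is the sum of one copy of each $\IC_{s\tau}$. By Lemma~\ref{lem:nonsplit}, the extension of $\delta\otimes M_{2d}$ by each of these is not split. So every Gysin map occurs in (\ref{eq:ker}) with a nonzero coefficient, and $\gr_{2d}H^d(X,\QQ_l)=S^\circ\otimes M_{2d}$. By Poincar\'e duality $\gr_0H^d(X,\QQ_l)$ has the same dimension, so it is the image of $\alpha_0$.
\end{proof}

\begin{example}\label{ex:helm}
Let $G$ be one of Helm's unitary groups, of signature $(1,1)$ at all $d$ real places of $F^+$. Then $\check\CD=(\PP^1)^d$, and for any $d$ and any splitting behavior of $p$ in $F^+$ we obtain isomorphisms of Hecke modules
$$\gr_{2j}H^d_{\new}\cong S_{\new}^{\oplus\binom dj},\qquad \gr_{2j+1}H^d_{\new}=0.$$
A prime of $F^+$ over $p$ of residue degree $f$ contributes $f$ pairs of nodes to $\CS$. The automorphism $\sigma$ permutes the pairs cyclically, and $\tau$ interchanges the two nodes of each pair. If $f$ is even there are two spherical $\sigma'$-orbits, and $G'$ is isomorphic to $G$ at this prime. If $f$ is odd there is a single orbit, and $G'$ comes there from the quaternion division algebra, as anticipated in \cite{He}, Remark 7.2.

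Suppose that $\CX$ is proper and $p$ is inert. Then the two varieties $X_J$ with $J$ nonempty have good reduction, so $H^d(X,\QQ_l)/H^d_{\new}$ is pure of weight $d$. The formula above thus describes $\gr_kH^d(X,\QQ_l)$ itself for all $k\neq d$. For even $d$, the cases $j=0$ and $j=d$ are \cite{He}, Theorem 7.3.
\end{example}

\begin{example}
For the Siegel variety of genus $g$, the group $G'$ is the group of quaternionic unitary similitudes of rank $g$ over the quaternion algebra ramified at $p$ and $\infty$. The number of copies of $S_{\new}$ in weight $2j$ is the coefficient of $t^j$ in $(1+t)(1+t^2)\cdots(1+t^g)$.
\end{example}

In the limit over $U^p$, the space $H^d_{\new}$ is a semisimple representation of $G(\A_f^p)$. By the theorem it is a sum of $e$ copies of the limit of the $S_{\new}$. The description of both spaces in the appendix then gives a correspondence of automorphic representations. Say that a representation of $G(\QQ_p)$ or $G'(\QQ_p)$ is {\em of Steinberg type} if it has an Iwahori-fixed vector and restricts to a multiple of the Steinberg representation on $G_1$, respectively on its inner form.

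\begin{corollary}
Let $\pi^p$ be an irreducible representation of $G(\A_f^p)$. The following are equivalent.
\begin{enumerate}
\item $\pi^p$ extends to a cuspidal automorphic representation of $G$ that is cohomological for constant coefficients and of Steinberg type at $p$.
\item $\pi^p$ extends to an infinite-dimensional automorphic representation of $G'$ that is trivial at infinity and of Steinberg type at $p$.
\end{enumerate}
\end{corollary}

\section{Integral coefficients}\label{sec:integral}

In this section $X$ is one of the varieties of \cite{He}, Theorem 7.3. Thus we are in Example~\ref{ex:helm}, with $\CX$ proper, $p$ inert, and $d$ even. Let $O$ and $O'$ be the two $\sigma'$-orbits, and let $\CG$ be the bipartite graph with edges $X'$ and vertices $X'_O\sqcup X'_{O'}$. For $\Lambda=\ZZ_l$ or $\ZZ/l^n$, the $p$-new quotient and the $p$-new submodule of the $\Lambda$-valued functions on $X'$ are
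$$S(\Lambda)^{\new}=H^1(\CG,\Lambda),\qquad S(\Lambda)_{\new}=H_1(\CG,\Lambda).$$
These are free $\Lambda$-modules, dual to each other.

We recall two facts from \cite{He}, sections 5 and 7. First, $Y$ is \'etale locally a product of nodal curves. Its closed strata $Y_F$ are indexed, reversing inclusions, by the faces $F$ of the cube $Q=[0,1]^d$, and $Y_Q=X'$. Second, if $F_0$ and $F_1$ are opposite facets, then $Y_{F_0}$ and $Y_{F_1}$ are disjoint unions of rational curves, and $C=Y_{F_0}\cup Y_{F_1}$ has dual graph $\CG$. In particular $H^1(C,\Lambda)=S(\Lambda)^{\new}$.

Let $\calC^i$ be the sum of the sheaves $\Lambda_{Y_F}$ over the faces of dimension $i$, with the cellular differential. Each stalk of $\calC^\bullet$ is the cochain complex of a face, so $\calC^\bullet$ is a resolution of $\Lambda_Y$. Its last term gives a map
$$c:S(\Lambda)^{\new}\to H^d(Y,\Lambda)\to H^d(X,\Lambda).$$
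Let $c^\vee:H^d(X,\Lambda)\to S(\Lambda)_{\new}$ be its transpose under Poincar\'e duality.

These are the edge maps in the weight spectral sequence of Helm's semistable resolution, which is defined by a triangulation of $Q$. Indeed, $E_1^{d,0}$ consists of one copy of the functions on $X'$ for each $d$-simplex. The interior $(d-1)$-simplices identify the copies, and those in the boundary kill the old forms, so $E_2^{d,0}=S(\Lambda)^{\new}$. By the acyclic carrier theorem there is an augmented chain map from the triangulation to $Q$ that sends each simplex into the smallest face containing it. It maps the pullback of $\calC^\bullet$ to the corresponding resolution on the semistable fiber, and so identifies $c$ with the edge map from $E_2^{d,0}$. By self-duality of the monodromy filtration defining the spectral sequence (see \cite{Sa}), $c^\vee$ is the edge map to $E_2^{-d,2d}=S(\Lambda)_{\new}$. The highest weight quotient $E_\infty^{-d,2d}$ is therefore the image of $c^\vee$.

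\begin{theorem}\label{thm:integral}
Take $\Lambda=\ZZ_l$, where $l$ is any prime other than $p$.
\begin{enumerate}
\item The map $c$ is injective, so that $E_\infty^{d,0}=S(\ZZ_l)^{\new}$.
\item Suppose that $U^p$ has an open normal subgroup $U^p_1$ with $U^p/U^p_1\cong\ZZ/l^n$, $n\geq1$, and $\nu(U^p_1)=\nu(U^p)$. Then the cokernel of $c^\vee$ has a quotient isomorphic to $\ZZ/l^n$. In particular the highest weight quotient is a proper sublattice of $S(\ZZ_l)_{\new}$, and the weight spectral sequence does not degenerate at $E_2$.
\end{enumerate}
For every $n$ there are arbitrarily small $U^p$ satisfying the hypothesis of (2).
\end{theorem}
\begin{proof}
The source of $c$ is free, and $c$ is injective after inverting $l$ by Helm's theorem. This proves (1).

For (2) we first work with coefficients $\Lambda=\ZZ/l^n$. Let $a$ be a $(d-1)$-cochain on $Q$ with values $\pm1$ on $F_0$ and $F_1$ and zero elsewhere, the signs being chosen to make it a cocycle. Since $Q$ is contractible and $d\geq2$, it is a coboundary. The map $\Lambda_Y[1-d]\to\calC^\bullet$ defined by $a$ is therefore null-homotopic. This map factors through the subcomplex
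$$\Lambda_{Y_{F_0}}\oplus\Lambda_{Y_{F_1}}\to\Lambda_{X'},$$
which sits in degrees $d-1$ and $d$ and is a resolution of $\Lambda_C[1-d]$. Taking $H^d$, we find that the composite
\begin{equation}\label{eq:zero}
H^1(Y,\Lambda)\to H^1(C,\Lambda)=S(\Lambda)^{\new}\stackrel{c}{\longrightarrow}H^d(X,\Lambda)
\end{equation}
is zero, where the first map is restriction.

The cover of $Y$ of level $U^p_1$ defines a class in $H^1(Y,\ZZ/l^n)$. Its restriction to $C$ is a homomorphism
$$\gamma:S(\ZZ_l)_{\new}=H_1(\CG,\ZZ_l)\to\ZZ/l^n.$$
The groups $K'_O$ and $K'_{O'}$ generate $G'^{\der}(\QQ_p)K'$. By strong approximation, the connected components of $\CG$ are therefore the fibers of $\nu$. Their number is the same at the levels $U^p$ and $U^p_1$. So the cover is connected over each component of $C$, and $\gamma$ is surjective.

For $x\in H^d(X,\ZZ_l)$, the element $\gamma(c^\vee x)$ is the cup product of $x$ with $c(\gamma)$, which vanishes by (\ref{eq:zero}). Hence $\gamma$ factors through the cokernel of $c^\vee$.

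For the last assertion, take the component of $U^p$ at $l$ to be the product of a small open subgroup of the center and a principal congruence subgroup of $G^{\der}(\QQ_l)$ of level $l^m$. For large $m$ the second factor has $\ZZ/l^m$ as a quotient.
\end{proof}

\begin{remark}
For a fixed level, the spectral sequence does degenerate for all but finitely many $l$, by a general result of Ito \cite{It}. The obstruction above comes from congruence covers. We do not determine the whole cokernel of $c^\vee$, nor its localizations at non-Eisenstein maximal ideals.
\end{remark}

\section{Appendix: Euler characteristics}

Here we prove the dimension formula used in Theorem~\ref{thm:main}. We work with complex coefficients. Let $G'_1$ be the inner form of $G_1$ contained in $G'_{\QQ_p}$, and let $r$ and $r'$ be the $\QQ_p$-ranks of $G_1$ and $G'_1$. Put
$$E=\sum_J(-1)^{|J/\sigma|}\chi(X_J),\qquad E'=\sum_J(-1)^{|J/\sigma'|}\#X'_J.$$
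The sums run over the spherical $J$ that are stable under $\sigma$, respectively $\sigma'$, and $|J/\sigma|$ is the number of orbits. We compute these sums first by volumes and then by representations.

\begin{lemma}\label{lem:volume}
We have $E=(-1)^deE'$.
\end{lemma}
\begin{proof}
Define local measures on $G$ and $G'$ by invariant forms of top degree that correspond under the inner twisting, with the same convergence factors. Let $A$ be the identity component of the real points of the maximal $\QQ$-split central torus. Inner forms have equal Tamagawa numbers \cite{Ko2}, so $G(\QQ)A\backslash G(\A)$ and $G'(\QQ)A\backslash G'(\A)$ have the same volume $m$. Put
$$\kappa=\frac{m}{\vol(U^p)\vol(G'(\RR)/A)}.$$
Since $U^p$ is sufficiently small, $\#X'_J=\kappa/\vol(K'_J)$.

Write $\CD=G(\RR)/K_\infty$, so that $\check\CD=G'(\RR)/K_\infty$. For the quotient measures we have $\vol(X_J(\CC))/\vol(\check\CD)=\kappa/\vol(K_J)$. The Euler forms of $\CD$ and $\check\CD$ have densities that differ by the factor $(-1)^d$; this is Hirzebruch's proportionality. The Gauss-Bonnet formula holds for arithmetic quotients even when they are not compact \cite{Ha}. Hence
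$$\chi(X_J)=(-1)^de\kappa/\vol(K_J).$$

We are left to show that
$$\sum_J\frac{(-1)^{|J/\sigma|}}{\vol(K_J)}=\sum_J\frac{(-1)^{|J/\sigma'|}}{\vol(K'_J)}.$$
All of these parahoric subgroups map onto $G^{\ab}(\ZZ_p)$. Their intersections with the factors of $G^{\der}$ outside $G_1$ are one and the same Iwahori subgroup. We may therefore replace $G$ and $G'$ by $G_1$ and $G'_1$. The two sums are then the densities of the Euler-Poincar\'e measures of these groups, multiplied by $(-1)^r$ and $(-1)^{r'}$. Their equality is \cite{Ko2}, Theorem 1.
\end{proof}

Let $h$ be the number of connected components of $X(\CC)$. It is the cardinality of $G^{\ab}(\QQ)^\dagger\backslash G^{\ab}(\A_f)/\nu(U^pK)$, where $G^{\ab}(\QQ)^\dagger$ consists of the rational points lying in the image of the center of $G(\RR)$ (\cite{Mi}, Theorem 5.17). The group $G'(\RR)$ is the product of its center and its derived group, so the Hasse principle for $G'^{\der}$ gives $\nu(G'(\QQ))=G^{\ab}(\QQ)^\dagger$. Moreover $\nu$ is surjective on $G'(\A_f)$, and $\nu(K')=\nu(K)$. Thus $h$ is also the number of fibers of $\nu$ on $X'$.

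\begin{lemma}\label{lem:spectral}
We have
$$E=(-1)^reh+\sum_i(-1)^i\dim H^i_{\new},\qquad E'=(-1)^{r'}h+\dim S_{\new}.$$
\end{lemma}
\begin{proof}
For an admissible representation $V$ of $G(\QQ_p)$, put
$$\EP(V)=\sum_J(-1)^{|J/\sigma|}\dim V^{K_J}.$$
The group $G_1(\QQ_p)K$ acts on the building of $G_1$ with an alcove as fundamental domain, and the $K_J$ are the stabilizers of its faces. So the spaces $V^{K_J}$, placed in degrees $r-|J/\sigma|$, form a complex that computes $H^*(G_1(\QQ_p),V)^K$ (\cite{BW}, X.2). If $V$ is unitary, the cohomology in degree $r$ is the space $V_{\new}$ of vectors in $V^K$ killed by the projections to $V^{K_J}$ for all nonempty $J$.

By a theorem of Casselman (\cite{BW}, XI.3), only two irreducible unitary representations of an isotropic, simply connected, almost simple $p$-adic group have cohomology. They are the trivial representation, in degree zero, and the Steinberg representation, in degree equal to the rank. Let $\pi$ occur in the discrete spectrum of $G$. If $\pi$ is one-dimensional, then $\EP(\pi_p)=(-1)^r\dim\pi_p^K$. Otherwise, since $G^{\rm ad}$ is $\QQ$-simple, strong approximation shows that no isotropic simple factor of $G_1$ fixes a nonzero vector of $\pi_p$. The cohomology is then concentrated in degree $r$, and $\EP(\pi_p)=\dim(\pi_p)_{\new}$. This is nonzero exactly when $\pi_p$ is of Steinberg type. The same reasoning applies to $G'$, and gives the formula for $E'$.

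Let $H^*_{\disc}$ be the $({\mathfrak g},K_\infty)$-cohomology of the discrete spectrum of $G(\QQ)A\backslash G(\A)/U^p$. Consider also the limit of the cohomology of the Shimura varieties as the level at $p$ shrinks. By Franke's spectral sequence (\cite{Fr}, Theorem 19), the Euler characteristics of the two differ by a combination of representations induced from proper rational parabolic subgroups $P$. Each of these has $\EP=0$. Indeed, $\EP$ is unchanged when the inducing representation is twisted by a power of the modulus character. Since $P\cap G_1$ is a proper parabolic subgroup of $G_1$, a general twist has no constituent with the cuspidal support of the trivial representation of $G_1$, and so has no cohomology. Hence
$$E=\sum_i(-1)^i\EP(H^i_{\disc}).$$

The one-dimensional representations contribute the invariant forms on the components of $X(\CC)$. These span a space of dimension $eh$ in even degrees, which accounts for the term $(-1)^reh$. It remains to see that the new part of $H^i_{\disc}$ has the dimension of $H^i_{\new}$. Interior cohomology contains cuspidal cohomology \cite{Bo}. It is also a subquotient of $L^2$-cohomology, which is $H^*_{\disc}$ by \cite{BC}. Finally, a discrete automorphic representation that is tempered at one place is cuspidal (\cite{Cl}, Proposition 4.10). We apply this to $G^{\der}$, viewed as an absolutely almost simple group over a totally real field. It shows that the new part of $H^i_{\disc}$ is cuspidal, so the three new parts agree.
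\end{proof}

\begin{proposition}\label{prop:euler}
We have $\sum_i(-1)^{i+d}\dim H^i_{\new}=e\dim S_{\new}$.
\end{proposition}
\begin{proof}
The groups $G$ and $G'$ differ only at $p$ and at infinity, where the ratios of their Kottwitz signs are $(-1)^{r-r'}$ and $(-1)^d$. The product formula for these signs \cite{Ko1} gives $r\equiv r'+d\pmod 2$. Now substitute Lemma~\ref{lem:spectral} into Lemma~\ref{lem:volume}. The terms involving $h$ cancel.
\end{proof}

\end{document}
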